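\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Sp}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathrm E}
\newcommand{\F}{\mathcal F}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Elog}{\mathcal E_{\log}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The Feedback ensemble]{The Feedback ensemble: optimal spherical designs with small logarithmic energy and small discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{31C20, 11K38, 05B30, 65D32.}
\keywords{Minimal logarithmic energy, spherical designs, cap discrepancy.}

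\begin{abstract}
We construct a random set of $N$ points on $\Sp^2$ that is always a well-separated spherical design of degree $c\sqrt N$ and always has logarithmic energy within $\varepsilon N$ of the minimum. With high probability it also attains Beck's bound $N^{-3/4}\sqrt{\log N}$ for the cap discrepancy. The tool is a rounding theorem, valid on every $\Sp^d$, that turns stratified samples into exact designs of optimal order without introducing bias or losing concentration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Energy, discrepancy and exactness on polynomials are the three classical measures of the quality of a set $\omega_N=\{x_1,\dots,x_N\}\subset\Sp^d$. The best results for each come from a different method: lattice patterns for the first, random sampling for the second and a fixed point theorem for the third. We show that one set can do the work of all three.

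Throughout, $d\ge2$, $\sigma$ is the uniform probability measure on $\Sp^d$, $\dist$ is the geodesic distance, and $\Pol_t$ is the space of polynomials of degree at most $t$ on $\Sp^d$.

\subsection{Logarithmic energy and Smale's 7th problem}
Let $m_N$ be the minimum on $\Sp^2$ of $\Elog(\omega_N)=-\sum_{i\ne j}\log\|x_i-x_j\|$. Smale \cite{Sm} asked for a fast algorithm that reaches $m_N+O(\log N)$. B\'etermin and Sandier \cite{BS} proved that
\[
m_N=WN^2-\tfrac12N\log N+C_{\log}N+o(N),\qquad W=\tfrac12-\log2,
\]
where $C_{\log}$ is at most the constant of the triangular lattice,
\[
C_\triangle=2\log2+\frac12\log\frac23+3\log\frac{\sqrt\pi}{\Gamma(1/3)}=-0.0556\ldots
\]
The recent preprint \cite{OAI} proves that $C_{\log}=C_\triangle$. We use this only to interpret our bound.

On the constructive side, the Diamond ensemble of Beltr\'an and Etayo \cite{BE}, made of randomly rotated regular polygons, has linear coefficient $-0.0492\ldots$ The coefficient $C_\triangle$ is reached in \cite{Ka}; see also \cite{St}.

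\subsection{Cap discrepancy}
The discrepancy of $\omega_N$ is
\[
D(\omega_N)=\sup_{\text{caps }S}\left|\frac{\#(\omega_N\cap S)}N-\sigma(S)\right|.
\]
Beck \cite{Be1,Be2} showed that it is always at least $c_dN^{-\frac12-\frac1{2d}}$. He also showed that this bound is attained, up to a factor of order $\sqrt{\log N}$, by independent points placed one in each cell of an equal area partition. The Diamond ensemble has discrepancy of order $N^{-1/2}$ \cite{Et}, although a deterministic variant has optimal $L^2$ discrepancy \cite{BMO}.

\subsection{Spherical designs}
The set $\omega_N$ is a \emph{$t$-design} if $\sum_iP(x_i)=N\int P\,d\sigma$ for all $P\in\Pol_t$. This forces $N\ge c_dt^d$ \cite{DGS}. Using the Brouwer degree, Bondarenko, Radchenko and Viazovska \cite{BRV1,BRV2} proved that well-separated $t$-designs exist for all $N\ge C_dt^d$; see \cite{XX} for the constant on $\Sp^2$.

Such designs have discrepancy $O(N^{-1/d})$ \cite{GT}, and on $\Sp^2$ their energy is $m_N+O(N)$ \cite{GS}. We know of no better published bounds for any designs of optimal order. The degree argument does not preserve Beck's bound: it moves the points by an uncontrolled fraction of their spacing, which may change the number of points in a cap by an amount of order $N^{1-1/d}$.

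\subsection{Main result: the Feedback ensemble}

\begin{thm}\label{main}
For every $\varepsilon>0$ there is $C$ such that for every $N\ge C$ there is a random set $\omega_N\subset\Sp^2$ of $N$ points with the following properties.
\begin{enumerate}
\item Almost surely, $\Elog(\omega_N)\le WN^2-\frac12N\log N+(C_\triangle+\varepsilon)N$.
\item Almost surely, $\omega_N$ is a $t$-design for $t=\lfloor\sqrt N/C\rfloor$, and $\dist(x_i,x_j)\ge 1/(C\sqrt N)$ for $i\neq j$.
\item With probability at least $1-1/N$, $D(\omega_N)\le CN^{-3/4}\sqrt{\log N}$.
\item For every $f\in L^2(\sigma)$, the average $\frac1N\sum_if(x_i)$ has mean $\int f\,d\sigma$ and variance at most $\frac CN\min_{P\in\Pol_t}\|f-P\|_2^2$.
\end{enumerate}
\end{thm}

The last three properties hold in every dimension.

\begin{thm}\label{maind}
There is $C=C(d)$ such that for all $t\ge1$ and $N\ge Ct^d$ there is a random $t$-design $\omega_N\subset\Sp^d$, with separation at least $N^{-1/d}/C$, that satisfies \textup{(4)} and, with probability at least $1-1/N$,
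\[
D(\omega_N)\le CN^{-\frac12-\frac1{2d}}\sqrt{\log N}.
\]
\end{thm}

For $t\asymp N^{1/d}$, property (4) gives root mean square error $O(N^{-s/d-1/2})$ on the unit ball of the Sobolev space $H^s(\Sp^d)$. This is the optimal order for randomized methods \cite{Ba}. Here a single unbiased rule with equal weights attains it for all $s\ge0$.

These results fall short of Smale's problem, which requires $O(\log N)$ in place of $\varepsilon N$. They also do not remove the factor $\sqrt{\log N}$ from Beck's bound, and we do not estimate the constants $C$.

\subsection{Structure of the paper}
Section \ref{sec:general} states the rounding theorem and Section \ref{sec:ens} describes the ensemble behind it. Section \ref{sec:ex} gives the two examples that yield Theorems \ref{maind} and \ref{main}. The proofs are in Section \ref{sec:proofs}, and Appendix \ref{app} evaluates a lattice sum.

\section{A general construction and a bound for its fluctuations}\label{sec:general}

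Put $h=N^{-1/d}$. Positive constants $c_d,C_d$ depend only on $d$ and may change from line to line. The construction starts from a local sampling rule.

\begin{defn}
Let $A\ge1$. An \emph{$A$-template} consists of a partition of $\{1,\dots,N\}$ into \emph{blocks} $I$ of size at most $A$ and, for each block, a centre $o_I\in\Sp^d$ and the law of a random tuple $(y_i)_{i\in I}$ of points of the ball $B(o_I,Ah)$. We require that the laws of $y_1,\dots,y_N$ add up to $N\sigma$.
\end{defn}

No joint law of different blocks is prescribed. We will often use that the number of indices whose law is supported in a set $S$ is at most $N\sigma(S)$, while the number of indices whose law charges $S$ is at least $N\sigma(S)$. In particular
\begin{equation}\label{ki}
k_i:=\#\{j:\dist(y_i,y_j)\le h\}\le C_dA^d .
\end{equation}

\begin{thm}\label{round}
Let $A\ge1$ and $0<\delta\le c_dA^{-d}$. There is $C=C(d,A,\delta)$ such that, for every $t\ge1$ and every $A$-template with $N\ge Ct^d$, one can define random points $x_1,\dots,x_N,y_1,\dots,y_N$ as follows.
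\begin{enumerate}
\item[(a)] Each tuple $(y_i)_{i\in I}$ has its prescribed law, and $\dist(x_i,y_i)\le\delta h$.
\item[(b)] The points $x_1,\dots,x_N$ form a $t$-design.
\item[(c)] $\dist(x_i,x_j)\ge c_d^{\,k_i^2}\delta h$ for $j\ne i$.
\item[(d)] The laws of the $x_i$ add up to $N\sigma$, and every Borel function with $|f|\le1/C$ satisfies
\[
\E\exp\Big(\sum_if(x_i)-N\int f\,d\sigma\Big)\le\exp\Big(C\sum_i\Var f(x_i)\Big).
\]
\end{enumerate}
\end{thm}

Thus the points satisfy a number of exact equations proportional to $N$, and yet they obey the Bernstein inequality of independent points.

\begin{cor}\label{cor}
After enlarging $C$, the set $\omega_N=\{x_i\}$ satisfies property \textup{(4)} of Theorem \ref{main} on $\Sp^d$, and $D(\omega_N)\le CN^{-\frac12-\frac1{2d}}\sqrt{\log N}$ with probability at least $1-1/N$.
\end{cor}

\section{The Feedback ensemble}\label{sec:ens}

\subsection{A heuristic argument}
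We reveal the coordinates of the points one digit at a time, and regard a partly revealed point as spread uniformly over a small cube. Red and blue points take turns. When the red points draw their digits they create an error on $\Pol_t$. We cancel it by tilting the probabilities of the next blue digits, and then exchange the colours. The error shrinks with the cubes and disappears in the limit. Each tilt is a \emph{linear} function of a centred error, so it creates no bias.

The ingredients have well-known ancestors. Random digits are used in Owen's scrambling \cite{Ow}, and error feedback in sigma--delta quantization \cite{DD}. We keep the tilts small by rounding through vertices of a polytope, as in the Beck--Fiala theorem \cite{BF} and in balanced sampling \cite{DT}.

\subsection{Three ingredients}
Fix a large integer $\kappa=\kappa(d)$. Divide each face of $[-1,1]^{d+1}$ into $\kappa^{kd}$ equal closed cubes and project them radially onto $\Sp^d$. The images are the \emph{cubes of generation $k$}. For a cube $Q$, let $\sigma_Q$ be the normalized restriction of $\sigma$ to $Q$, and let $b_Q=\int x\,d\sigma_Q\in\R^{d+1}$. For small $w\in\R^{d+1}$, the \emph{$w$-tilted law} on the children $Q'$ of $Q$ is
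\begin{equation}\label{tilt}
\frac{\sigma(Q')}{\sigma(Q)}\big(1+\langle w,b_{Q'}-b_Q\rangle\big).
\end{equation}
Under this law $b_{Q'}$ has mean $b_Q+\Sigma_Qw$, where $\Sigma_Q$ is its covariance matrix for $w=0$.

\begin{lem}\label{cubes}
If $\kappa$ is large enough, every cube $Q$ of generation $k$ has these properties.
\begin{enumerate}
\item[(i)] Its diameter is at most $C_d\kappa^{-k}$, and its distance to any disjoint cube of generation $k$ is at least $c_d\kappa^{-k}$.
\item[(ii)] The children of $Q$ that meet a given cube of generation $k+1$ have total measure at most $\sigma(Q)/3$.
\item[(iii)] If $Q\subset B(z,c_d)$ and $w\perp z$, then $\langle\Sigma_Qw,w\rangle\ge c_d\kappa^{-2k}|w|^2$.
\end{enumerate}
\end{lem}

\begin{lem}\label{coupling}
All random variables in this lemma take finitely many values.
\begin{enumerate}
\item[(i)] Let $Z_1,\dots,Z_n$ have given laws, and let $\phi_j(Z_j)$ take values in a subset of $\R^{d+1}$ of diameter at most $r$. There is a coupling for which always
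$\big|\sum_j(\phi_j(Z_j)-\E\phi_j(Z_j))\big|\le(d+1)r$.
\item[(ii)] Let $Z,Z'$ have given laws, and let some pairs of values be forbidden. Suppose that each value of either variable forbids a set of values of the other of probability at most $1/2$. Then some coupling avoids all forbidden pairs.
\end{enumerate}
\end{lem}

A \emph{flow} is an $\R^{d+1}$-valued measure $\beta$ on $\Sp^d$. We write $|\beta|$ for its total variation, and let it act on polynomials by $\beta[P]=\int\langle\nabla P,d\beta\rangle$, where $\nabla$ is the spherical gradient.

The geodesic arc from $o$ to $x$, with its unit tangent and arc length, is a flow $[o,x]$ with total mass $x-o$ and action $P(x)-P(o)$. Hence a signed measure $\xi$ of mass zero on a small ball $B(o,r)$ is \emph{represented} by the flow $\beta=\int[o,x]\,d\xi(x)$. This flow is linear in $\xi$, is supported in the same ball, and satisfies
\begin{equation}\label{flow}
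\beta[P]=\int P\,d\xi,\qquad\beta(\Sp^d)=\int x\,d\xi(x),\qquad|\beta|\le r|\xi|.
\end{equation}

Let $\{z_\alpha\}$ be a maximal $\rho$-separated set, with Voronoi partition $\{U_\alpha\}$. An \emph{$\alpha$-flow} is a flow supported in $B(z_\alpha,2\rho)$. For such a flow, $\pi_\alpha\beta$ is the orthogonal projection of $\beta(\Sp^d)$ onto $z_\alpha^\perp$.

\begin{lem}\label{feedback}
For each $\alpha$ let $R_\alpha$ be a linear map from $z_\alpha^\perp$ to $\alpha$-flows with $\pi_\alpha R_\alpha v=v$ and $|R_\alpha v|\le C_d|v|$. If $t\rho$ is small enough in terms of $d$, there is a linear map from families $(\beta_\alpha)$ of $\alpha$-flows to families of vectors $v_\alpha\in z_\alpha^\perp$ such that
\[
\sum_\alpha(\beta_\alpha+R_\alpha v_\alpha)[P]=0\quad(P\in\Pol_t),\qquad
|v_\alpha+\pi_\alpha\beta_\alpha|\le\sum_{\gamma}G_{\alpha\gamma}|\beta_\gamma| .
\]
Here $G$ is a nonnegative symmetric matrix with row sums at most $C_dt\rho$.
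\end{lem}

\subsection{The actual construction}\label{sec:constr}
Fix a template and $\delta$. Let $\rho=Lh$, where $L\ge32(A+2)$ will be chosen in terms of $d,A,\delta$. Let $k_0$ be the first generation for which the diameter bound of Lemma \ref{cubes}(i) is at most $\delta h$. Thus $\kappa^{-k_0}\asymp\delta h$.

A block and its indices belong to \emph{cluster} $\alpha$ if $o_I\in U_\alpha$. They are initially \emph{blue} if $o_I\in B(z_\alpha,\rho/4)$, and \emph{red} otherwise. The \emph{steering} indices of cluster $\alpha$ are its initially red indices together with those for which $o_I\in B(z_\alpha,\rho/8)$.

A cluster has at most $C_dL^d$ indices. It has at least $c_dL^d$ steering indices of each colour: count the laws that charge $B(z_\alpha,\rho/16)$ and those that charge $B(z_\alpha,7\rho/16)\setminus B(z_\alpha,5\rho/16)$.

The construction runs in steps $n=1,2,\dots$, and $\F_n$ denotes the history of the first $n$ steps. The red indices are \emph{active} at odd steps and the blue ones at even steps. At step $n$ each active index $i$ has a \emph{parent} cube $Q_i$ of generation $k=k_0+\lceil n/2\rceil-1$, and it chooses a child $Q_i'$. Put $r_n=\kappa^{-k}$. The step receives vectors $w_\alpha\in z_\alpha^\perp$ from the previous one, with $w_\alpha=0$ for $n=1$.

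\medskip\noindent\emph{Units and their laws.}
Given its parent, an active steering index of cluster $\alpha$ uses the $w_\alpha$-tilted law. The other active indices use the untilted law. The indices are grouped into \emph{units}.

For $n\le2$ the units are the active blocks. The parents in a block have the law of the cubes of generation $k_0$ that contain its template points. Given the parents, the children are independent.

After step 2, join two indices if their chosen cubes meet. From then on the units are the connected components of this graph, and the parent of an index is the cube it last chose. Every component that contains a red index is painted entirely red, and every component is assigned to the cluster of its first index.

Joined indices have template points at distance at most $2\delta h$. By \eqref{ki} and $\delta\le c_dA^{-d}$, a simple path starting at $i$ cannot leave $B(y_i,h)$. So the component of $i$ has at most $k_i$ elements, and no steering index changes colour.

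List the pairs of indices in each component. The $\ell$-th time the component is active, its $\ell$-th pair, if there is one, is coupled so as to choose disjoint children. Its other indices choose independently.

\medskip\noindent\emph{The draw.}
In each cluster, couple the active units by Lemma \ref{coupling}(i), taking for $\phi$ the sum of the $b_{Q_i'}$ over the unit. Draw different clusters independently. For each active $i$ put
\[
\xi_{n,i}=\sigma_{Q_i'}-\E[\sigma_{Q_i'}\mid\F_{n-1}].
\]
Represent this measure by a flow based at $o_I$ if $n\le2$, and at a fixed point of $Q_i$ if $n\ge3$. Let $\beta_\alpha$ be the sum of these flows over the active units of cluster $\alpha$. It is an $\alpha$-flow with conditional mean zero, and by \eqref{flow}
\begin{equation}\label{beta}
|\pi_\alpha\beta_\alpha|\le C_0r_n,\qquad|\beta_\alpha|\le C_0L^dr_n ,
\end{equation}
where $C_0=C_0(d,A,\delta)$ does not depend on $L$.

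\medskip\noindent\emph{The feedback.}
Consider the $n_\alpha\ge c_dL^d$ steering indices of cluster $\alpha$ that are active at step $n+1$. A tilt $w\perp z_\alpha$ changes the mean of $\sigma_{Q_i'}$ at that step by
\begin{equation}\label{theta}
\sum_{Q'\text{ child of }Q_i}\frac{\sigma(Q')}{\sigma(Q_i)}\langle w,b_{Q'}-b_{Q_i}\rangle\,\sigma_{Q'} .
\end{equation}
Represent \eqref{theta} by a flow based in $Q_i$ and add over these indices. If $n+1=2$, also average over the law of the parents.

The result is an $\alpha$-flow of total variation at most $C_dn_\alpha r_{n+1}^2|w|$. Its image under $\pi_\alpha$ is $S_\alpha w$, where $S_\alpha\ge c_dn_\alpha r_{n+1}^2$ on $z_\alpha^\perp$ by Lemma \ref{cubes}(iii). Let $R_\alpha v$ be the flow obtained for $w=S_\alpha^{-1}v$. Apply Lemma \ref{feedback} to $(\beta_\alpha)$, and pass $w_\alpha=S_\alpha^{-1}v_\alpha$ to step $n+1$.

\begin{prop}\label{welldef}
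If $L$, and then $C$, are large enough in terms of $d,A,\delta$, and $N\ge Ct^d$, then every step is well defined and $|\langle w_\alpha,b_{Q'}-b_Q\rangle|\le1/2$ in every tilted law used.
\end{prop}

The cubes chosen by index $i$ decrease to a point $x_i$. We call $\{x_1,\dots,x_N\}$ the \emph{Feedback ensemble} of the template. The tuples $(y_i)_{i\in I}$ are drawn from their template laws, conditioned on the parents selected at steps 1 and 2.

\section{Concrete examples of the Feedback ensemble}\label{sec:ex}

\subsection{A simple example}
Partition $\Sp^d$ into $N$ sets of equal measure and diameter at most $C_dh$ \cite{Le}. Let each block be a single point, uniform on one of these sets. This is a $C_d$-template, so Theorem \ref{round}, \eqref{ki} and Corollary \ref{cor} give Theorem \ref{maind}.

\subsection{A quasioptimal example}\label{sec:tri}
As in \cite{BE}, we cut $\Sp^2$ along parallels and randomize phases. Our blocks, however, are pieces of a nearly triangular lattice. The lattice is placed obliquely, so that no charge accumulates along the sides of a cell.

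Let $p^2-3q^2=1$ with $p,q$ large positive integers. The lattice
\[
\mathcal L^*=\{(qa+pb,\,qa-pb):a,b\in\Z,\ a\equiv b\bmod2\}
\]
has index $m=4pq$ in $\Z^2$, so its dual $\mathcal L$ has $m$ points in $[0,1)^2$. Since $p/q\to\sqrt3$, the lattices $\Lambda_m=\sqrt m\,\mathcal L$ converge to a triangular lattice of covolume one.

\begin{lem}\label{pell}
In every axis-parallel rectangle $S\subset[0,1)^2$, every translate of $\mathcal L$ has $m\operatorname{area}(S)+O(\log^2m)$ points.
\end{lem}

Let $N$ be large in terms of $m$. Put $s=\sqrt{4\pi m/N}$, $M=\lfloor\pi/s\rfloor$ and
\[
n_j=\Big\lfloor\frac Nm\sin^2\frac{\pi j}{2M}\Big\rfloor,\qquad1\le j\le M-1 .
\]
Draw the parallels that bound northern caps of measure $mn_j/N$. Cut the band between parallels $j$ and $j+1$ along meridians into $n_{j+1}-n_j$ congruent \emph{cells}, and count the two polar caps as cells too. Parallel $j$ has colatitude $\pi j/M+O(s/\min(j,M-j))$, and
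\[
n_{j+1}-n_j=2M\sin\frac{\pi(j+1/2)}M+O(1).
\]
Every cell therefore has diameter $O(s)$ and measure $k/N$ for an integer $k\asymp m$.

A cell is \emph{regular} if it lies in a band with $\sqrt M\le j\le M-\sqrt M$. The other $O(M)$ cells are \emph{exceptional}. For a regular cell $\Omega$, let $\Phi_\Omega:[0,1]^2\to\Omega$ be affine in longitude and height. This map preserves normalized area. By the estimates above, as $N\to\infty$ and uniformly in $\Omega$,
\begin{equation}\label{chart}
(D\Phi_\Omega)^{T}D\Phi_\Omega=s^2(\mathrm{Id}+o(1)),\qquad|D^2\Phi_\Omega|=o(s).
\end{equation}

A regular cell carries one block, $\Phi_\Omega((\mathcal L+u)\cap[0,1)^2)$, with $u$ uniform in $[0,1)^2$. An exceptional cell of measure $k/N$ carries $k$ blocks, each a single point uniform on the cell. This is an $A$-template with $A=O(m)$, so for large $m$ we may take $\delta=m^{-3}$.

\begin{prop}\label{energy}
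Given $\varepsilon>0$, if $m$ and then $N$ are large enough, the Feedback ensemble of this template almost surely has energy at most $WN^2-\frac12N\log N+(C_\triangle+\varepsilon)N$.
\end{prop}

Together with Theorem \ref{round}, \eqref{ki} and Corollary \ref{cor}, this gives Theorem \ref{main}.

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Lemma \ref{cubes}}
The radial projection $\Psi$ is bi-Lipschitz, which gives (i). A cube of generation $k+1$ meets at most $3^d$ children of $Q$. Each has relative measure $O(\kappa^{-d})$, with a constant independent of $\kappa$. This gives (ii) and fixes $\kappa$.

On each face $\Psi$ is a smooth immersion. Two children that are adjacent in the $j$-th coordinate have barycentres differing by $2\kappa^{-k-1}\partial_j\Psi+O(\kappa^{-2k})$. The vectors $\partial_j\Psi$ form a uniformly nondegenerate basis of a tangent space close to $z^\perp$. So for some $j$ this difference has scalar product at least $c_d\kappa^{-k}|w|$ in modulus with $w$. Every child has probability at least $c_d$, and (iii) follows. \qed

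\subsection{Proof of Lemma \ref{coupling}}
(i) Consider the polytope of $n$-tuples of laws for which $\sum_j\E\phi_j$ has the given value. It is defined by nonnegativity and $n+d+1$ linear equations. A vertex thus has at most $n+d+1$ nonzero coordinates, so all but at most $d+1$ of its laws are point masses. Write the given tuple as an average of vertices, pick a vertex accordingly, and sample independently from its laws.

(ii) Let $S$ be a nonempty set of values of $Z$. The values of $Z'$ allowed with some element of $S$ have probability at least $1/2$. If $\Pr(Z\in S)>1/2$, every value of $Z'$ is allowed with some element of $S$. The weighted form of Hall's marriage theorem gives the coupling. \qed

\subsection{Proof of Lemma \ref{feedback}}
There is a symmetric polynomial kernel $K$ that reproduces $\Pol_{t+1}$ with respect to $\sigma$ and satisfies
\[
|\nabla_yK(x,y)|\le C_dt^{d+1}(1+t\dist(x,y))^{-d-1};
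\]
see \cite[Section 2.6]{DX}. The components of $\nabla P$ belong to $\Pol_{t+1}$ when $P\in\Pol_t$.

Given $\beta=(\beta_\gamma)$, put
\[
\tilde\beta_\gamma=\beta_\gamma-R_\gamma\pi_\gamma\beta_\gamma-c_\gamma z_\gamma\delta_{z_\gamma},
\]
with the scalar $c_\gamma$ chosen so that the total mass is zero. Then $|\tilde\beta_\gamma|\le C_d|\beta_\gamma|$. The last term acts trivially, because $\nabla P(z_\gamma)\perp z_\gamma$. Let $(\mathcal T\beta)_\alpha$ be the flow on $U_\alpha$ whose density with respect to $\sigma$ is
\[
\sum_\gamma\int K(x,y)\,d\tilde\beta_\gamma(y)=\sum_\gamma\int\big(K(x,y)-K(x,z_\gamma)\big)\,d\tilde\beta_\gamma(y).
\]
By the reproducing property,
\begin{equation}\label{iter}
\sum_\alpha\beta_\alpha[P]=\sum_\alpha\big(R_\alpha\pi_\alpha\beta_\alpha+(\mathcal T\beta)_\alpha\big)[P],\qquad P\in\Pol_t .
\end{equation}
The kernel bound gives $|(\mathcal T\beta)_\alpha|\le\sum_\gamma g_{\alpha\gamma}|\beta_\gamma|$, where
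\[
g_{\alpha\gamma}=C_d(t\rho)^{d+1}(1+t\dist(z_\alpha,z_\gamma))^{-d-1}.
\]
The $z_\gamma$ are $\rho$-separated, so the row sums of $g$ are at most $C_dt\rho\le1/2$. Iterating \eqref{iter}, we may take $v_\alpha=-\sum_{j\ge0}\pi_\alpha(\mathcal T^j\beta)_\alpha$ and $G=\sum_{j\ge1}g^j$. \qed

\subsection{Proof of Proposition \ref{welldef}}
Suppose the bound holds at step $n$, as it does for $n=1$. Then \eqref{tilt} is a probability law, at most $3/2$ times the untilted one. Lemmas \ref{cubes}(ii) and \ref{coupling}(ii) provide the couplings with disjoint children, so step $n$ is well defined.

By \eqref{beta} and Lemma \ref{feedback}, $|v_\alpha|\le C_0(1+C_dt\rho L^d)r_n$. Since $r_{n+1}\ge r_n/\kappa$, at step $n+1$ we have
\[
|\langle w_\alpha,b_{Q'}-b_Q\rangle|\le\frac{C_d|v_\alpha|}{n_\alpha r_{n+1}}\le C_dC_0\big(L^{-d}+t\rho\big).
\]
Choose $L$ so that the first term is at most $1/4$. As $\rho\le t\rho\le LC^{-1/d}$, a large $C$ makes the second term at most $1/4$. It also ensures the smallness conditions in Lemmas \ref{cubes}(iii) and \ref{feedback}. \qed

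\subsection{Proof of Theorem \ref{round}}
In this subsection, constants $C$ depend on $d,A,\delta$.

\subsubsection{Parts (a) and (c)}
Tilts do not change the law of the initial parents, and $x_i,y_i$ lie in the same initial parent. This gives (a). Indices in different components have disjoint cubes of generation $k_0+1$. Two indices in the component of $i$ have disjoint cubes by generation $k_0+1+\binom{k_i}2$. Lemma \ref{cubes}(i) gives (c).

\subsubsection{Part (b) and the laws of the points}
Let $\mu_i$ be the mean of $\sigma_{Q_i}$ for the initial parent $Q_i$. Summing over the cubes of generation $k_0$,
\[
\sum_i\mu_i=\sum_QN\sigma(Q)\sigma_Q=N\sigma .
\]
Let $\nu_{n,i}=\sigma_Q$, where $Q$ is the last cube chosen by $i$ up to step $n$, and let $\nu_{n,i}=\mu_i$ if $i$ has not yet been active. Then
\[
\nu_{n,i}-\nu_{n-1,i}=\theta_{n,i}+\xi_{n,i},
\]
where $\theta_{n,i}$ is the change of mean caused by the tilt. Both terms vanish for inactive $i$, and $\theta_{1,i}=0$.

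The feedback makes $\sum_i(\xi_{n,i}+\theta_{n+1,i})$ vanish on $\Pol_t$. Hence, for $P\in\Pol_t$,
\[
\sum_i\int P\,d\nu_{n,i}-N\int P\,d\sigma=\sum_i\int P\,d\xi_{n,i}=O(Nr_n\|\nabla P\|_\infty).
\]
Letting $n\to\infty$ proves (b).

For $n\ge2$, the steering indices of step $n+1$ chose their parents at step $n-1$. For $n=1$, only the fixed law of their parents is used. So \emph{the tilts of step $n+1$ are linear in the flows of step $n$, with $\F_{n-1}$-measurable coefficients}. These flows have conditional mean zero, whence $\E\theta_{n+1,i}=0$. Thus $\E\nu_{n,i}=\mu_i$ for all $n$, and $x_i$ has law $\mu_i$.

\subsubsection{The exponential bound}
For a random variable with $|Z|\le1$, differentiating $\log\E e^{uZ}$ twice in $u$ gives
\begin{equation}\label{mgf}
\E Z+\tfrac1{15}\Var Z\le\log\E e^Z\le\E Z+4\Var Z .
\end{equation}
Let $\lambda\ge1$ be a constant to be fixed; the constants $C$ below do not depend on it. Let $f$ be continuous with $|f|\le1/\lambda$, and put
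\[
F(Q)=\frac1\lambda\log\int e^{\lambda f}d\sigma_Q,\qquad
X_n=\sum_i\frac1\lambda\log\int e^{\lambda f}d\nu_{n,i}.
\]

At step $n$, write $\E_0$ and $\Var_0$ for the untilted conditional law of $Q_i'$, and $\E_1$ for its actual conditional law. Summing over the active indices, define
\[
a_n=\sum\Var_0F(Q_i'),\quad
\Theta_n=\sum(\E_1-\E_0)F(Q_i'),\quad
\Xi_n=\sum\big(F(Q_i')-\E_1F(Q_i')\big).
\]
The term of an active $i$ is $\lambda^{-1}\log\E_0e^{\lambda F(Q_i')}$ in $X_{n-1}$, and $F(Q_i')$ in $X_n$. By \eqref{mgf},
\begin{equation}\label{drift}
X_n-X_{n-1}\le\Theta_n+\Xi_n-\frac\lambda{15}a_n .
\end{equation}

Let $e_{n+1,\alpha}^2$ be the part of $a_{n+1}$ due to the steering indices of cluster $\alpha$. It is $\F_{n-1}$-measurable and at most $C/\lambda^2$. The factor $\langle w_\alpha,b_{Q'}-b_Q\rangle$ has untilted mean zero, so by Cauchy--Schwarz
\begin{equation}\label{Theta}
|\Theta_{n+1}|\le\frac C{r_n}\sum_\alpha|v_\alpha|\,e_{n+1,\alpha}.
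\end{equation}

By linearity we can write $\Xi_n+\Theta_{n+1}=\sum_\gamma Z_\gamma$, where $Z_\gamma$ depends only on $\F_{n-1}$ and the draw in cluster $\gamma$ at step $n$. Given $\F_{n-1}$, the $Z_\gamma$ are independent and centred.

The part of $Z_\gamma$ that comes from $\Xi_n$ is a sum of at most $C$ terms of size at most $2/\lambda$. Tilted variances are at most $3/2$ times the untilted ones, so the variances of these parts add up to at most $Ca_n$.

For the part that comes from $\Theta_{n+1}$, apply \eqref{Theta} and Lemma \ref{feedback} to the single flow $\beta_\gamma$. By \eqref{beta}, this part is at most $C\sum_\alpha(\mathrm{Id}+G)_{\alpha\gamma}e_{n+1,\alpha}$ in modulus. The matrix $\mathrm{Id}+G$ is bounded on $\ell^\infty$ and, by Schur's test, on $\ell^2$. Therefore
\[
|Z_\gamma|\le\frac{C_1}\lambda,\qquad
V_n:=\sum_\gamma\E[Z_\gamma^2\mid\F_{n-1}]\le C_1(a_n+a_{n+1})
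\]
for some $C_1=C_1(d,A,\delta)\ge1$.

Take $\lambda=30C_1$. Since $e^z\le1+z+z^2$ for $|z|\le1$, the process $\exp\sum_{j\le n}(\Xi_j+\Theta_{j+1}-V_j)$ is a supermartingale. Adding up \eqref{drift}, we obtain
\[
\E\exp\big(X_n-X_0+\Theta_{n+1}-C_1a_{n+1}\big)\le1 .
\]
As $n\to\infty$, the continuity of $f$ gives $X_n\to\sum_if(x_i)$, $\Theta_{n+1}\to0$ and $a_{n+1}\to0$. By Fatou's lemma and \eqref{mgf},
\[
\log\E e^{\sum_if(x_i)}\le X_0\le N\int f\,d\sigma+4\lambda\sum_i\Var f(x_i).
\]
A Borel function with $|f|\le1/\lambda$ is a $\sigma$-almost everywhere limit of continuous functions with the same bound. Since $\mu_i\le N\sigma$, dominated convergence completes the proof of (d). \qed

\subsection{Proof of Corollary \ref{cor}}
Apply (d) to $uf$, with $f$ bounded, and let $u\to0$. This gives
\[
\Var\sum_if(x_i)\le2C\sum_i\Var f(x_i)\le2CN\|f\|_2^2 .
\]
Truncation and Fatou's lemma extend the bound to $L^2$. By (b), we may replace $f$ by $f-P$ for any $P\in\Pol_t$. This proves (4).

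For a cap $S$, the variable $1_S(x_i)$ is constant unless $B(o_I,(A+1)h)$ meets $\partial S$. At most $CN^{1-1/d}$ indices have this property. Apply (d) to $\pm u1_S$ with $u=(N^{1/d-1}\log N)^{1/2}$. For some $C'=C'(d,A,\delta)$ and every $k>0$, Markov's inequality gives
\[
\Pr\Big(|\#(\omega_N\cap S)-N\sigma(S)|>k\sqrt{N^{1-1/d}\log N}\Big)\le2N^{C'-k}.
\]
There is a family of $O(N^{d+1})$ caps such that every cap lies between two members whose measures differ by $O(1/N)$. A union bound with $k$ large finishes the proof. \qed

\subsection{Proof of Lemma \ref{pell}}
Let $0\ne(k_1,k_2)\in\mathcal L^*$ with $|k_1|,|k_2|\le q^2$. Then $|b|\le q^2/p\le q/\sqrt3$, so
\[
|k_1k_2|=|q^2(a^2-3b^2)-b^2|\ge q^2/2 .
\]
By the Erd\H os--Tur\'an--Koksma inequality \cite[Chapter 2]{KN}, the error in the lemma is at most a constant times $m/q^2+m\sum|k_1k_2|^{-1}$, summed over these vectors.

Split the vectors according to their signs and the dyadic sizes $2^u,2^v$ of their coordinates. The bound above also applies to differences of vectors in one class. So a class has $O(2^{u+v}/q^2)$ elements and contributes $O(q^{-2})$ to the sum. There are $O(\log^2m)$ classes, and $m\asymp q^2$. \qed

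\subsection{Proof of Proposition \ref{energy}}
We use only (a) and (c) of Theorem \ref{round}. In this subsection $C$ and $c$ are absolute constants, and norms refer to surface area. We write $\epsilon_m$ for any quantity that tends to zero, uniformly in the realization, when first $N\to\infty$ and then $m\to\infty$. Put
\[
\eta=\sqrt{4\pi/N}=s/\sqrt m,\qquad T=(\log m)^6,\qquad\tau=T\eta^2 .
\]

Let $H_u(x,y)$ be the heat kernel of $\Sp^2$, and let $J=\int_0^\tau H_u\,du$. The Legendre expansion of the logarithm gives
\[
-\log\|x-y\|=W+2\pi\int_0^\infty\Big(H_u(x,y)-\frac1{4\pi}\Big)du .
\]
Splitting the integral at $\tau$,
\begin{equation}\label{split}
\Elog(\omega_N)=WN(N-1)+2\pi\Big(\mathcal A-N\mathcal B+\sum_{i\ne j}J(x_i,x_j)-(N-1)T\Big).
\end{equation}
Here $\mathcal A=\sum_{i,j}\int_\tau^\infty(H_u(x_i,x_j)-\frac1{4\pi})\,du$ includes the diagonal. With $\gamma_0$ denoting Euler's constant,
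\begin{equation}\label{B}
4\pi\mathcal B=\sum_{\ell\ge1}\Big(\frac1\ell+\frac1{\ell+1}\Big)e^{-\ell(\ell+1)\tau}=-\log\tau+\gamma_0-1+o(1).
\end{equation}
We use the standard bound $H_u\le Cu^{-1}e^{-\dist^2/(5u)}$ for $u\le1$. We also use that $H_u$ converges to the planar heat kernel under parabolic rescaling.

\subsubsection{The long range term}
Expansion in spherical harmonics shows that
\[
\mathcal A^{1/2}=\sup\Big\{\Big|\sum_if(x_i)-N\int f\,d\sigma\Big|:\ f=e^{\tau\Delta/2}g,\ \|\nabla g\|_2\le1\Big\}.
\]
For such $f$ we have $\|\nabla f\|_2\le1$ and, by Bochner's identity, $\|\nabla^2f\|_2\le\|\Delta f\|_2\le C\tau^{-1/2}$.

Infinitesimal rotations commute with $\Delta$, so Jensen's inequality gives $|\nabla f|^2\le e^{\tau\Delta/2}|\nabla g|^2$. Let $f_\Omega$ be the supremum of $|\nabla f|$ within distance $Cs$ of the cell $\Omega$. Since $\tau\le s^2$, the Gaussian bound yields
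\begin{equation}\label{sup}
\sum_\Omega f_\Omega^2\le C/\tau .
\end{equation}

By \eqref{sup} and Cauchy--Schwarz, replacing each $x_i$ by $y_i$ changes the sum by at most
\[
C\delta hm\sqrt{N/m}\,\tau^{-1/2}=\epsilon_m\sqrt N .
\]
In the same way, the exceptional cells contribute at most $Cms\sqrt M\,\tau^{-1/2}=O_m(N^{1/4})$ to the integration error.

On a regular cell apply the Koksma--Hlawka inequality \cite[Chapter 2]{KN} to $\phi=f\circ\Phi_\Omega$. The Hardy--Krause variation of $\phi$ is at most $C\int(|\nabla\phi|+|\nabla^2\phi|)$. By Lemma \ref{pell} and \eqref{chart}, the error on $\Omega$ is at most
\[
C\log^2m\int_\Omega\big(|\nabla^2f|+s^{-1}|\nabla f|\big).
\]
The sum over the regular cells is at most $C(T^{-1/2}+m^{-1/2})\sqrt N\log^2m$. We conclude that
\begin{equation}\label{A}
\mathcal A=\epsilon_mN .
\end{equation}

\subsubsection{The short range term}
If $\dist(x,y)=r\eta$, then
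\begin{equation}\label{J}
0\le J(x,y)\le C\big(1+\log_+(\sqrt T/r)\big)e^{-r^2/(5T)} .
\end{equation}
As $N\to\infty$, $J(x,y)$ tends, locally uniformly in $r>0$, to
\[
j_T(r)=\int_0^T\frac{e^{-r^2/(4u)}}{4\pi u}\,du,\qquad\text{and}\quad|j_T'(r)|\le\frac1{2\pi r}.
\]
For $r\ge1$, a ball of radius $r\eta$ contains at most $Cr^2$ points $y_j$ of regular cells, and at most $Cmr^2$ points in all. By \eqref{J}, for every $i$ the indices with $\dist(y_i,y_j)>T\eta$ contribute at most $CmTe^{-cT}=\epsilon_m$ to $\sum_{j\ne i}J(x_i,x_j)$. For the remaining $j$ there are three cases.

\emph{First case: $y_i$ lies in a regular cell, farther than $T\eta$ from its boundary.} The $O(T^2)$ remaining points belong to the same block. By \eqref{chart} and (a), they contribute at most
\[
\mathcal S+C\delta T^2+o(1),\qquad\mathcal S:=\sum_{v\in\Lambda_m\setminus\{0\}}j_T(|v|).
\]

\emph{Second case: $y_i$ is within $T\eta$ of an exceptional cell.} There are $O_m(\sqrt N)$ such $i$. Each contributes $O_m(1)$, by (c), \eqref{ki} and \eqref{J}.

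\emph{Third case: all other $i$.} These lie within $T\eta$ of the boundary of a regular cell, so there are at most $CNT/\sqrt m$ of them. Here $k_i\le C$. By (c) and \eqref{J}, the $O(1)$ indices with $\dist(y_i,y_j)\le\eta$ contribute at most $C\log(T/\delta)\le CT$. By \eqref{J}, the others contribute at most $CT$.

Since $\mathcal S\ge0$ and $T^2/\sqrt m\to0$,
\begin{equation}\label{S}
\sum_{i\ne j}J(x_i,x_j)\le N(\mathcal S+\epsilon_m).
\end{equation}

\subsubsection{Conclusion}
Insert \eqref{B}, \eqref{A} and \eqref{S} into \eqref{split}, and use $\tau=4\pi T/N$. This gives
\[
\frac{\Elog(\omega_N)-WN^2+\frac12N\log N}N\le\log2+\frac{\log(4\pi T)+4\pi(\mathcal S-T)-\gamma_0}2+\epsilon_m .
\]
By Lemma \ref{lattice}, the right-hand side is $C_\triangle+\epsilon_m$. \qed

\appendix
\section{The constant of the triangular lattice}\label{app}

\begin{lem}\label{lattice}
Let $\Lambda$ be a lattice of covolume one and $\mathcal S=\sum_{v\in\Lambda\setminus\{0\}}j_T(|v|)$. As $T\to\infty$ and $\Lambda$ tends to a triangular lattice,
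\[
\log2+\tfrac12\big(\log(4\pi T)+4\pi(\mathcal S-T)-\gamma_0\big)\longrightarrow C_\triangle .
\]
\end{lem}

\begin{proof}
Put $\vartheta(a)=\sum_{v\in\Lambda}e^{-\pi a|v|^2}$, $\zeta_\Lambda(z)=\sum_{v\ne0}|v|^{-2z}$ and $a_0=1/(4\pi T)$. Then $4\pi\mathcal S=\int_{a_0}^\infty(\vartheta-1)\,da/a$. By Poisson summation, $\vartheta(a)=a^{-1}(1+O(e^{-c/a}))$ as $a\to0$, locally uniformly in $\Lambda$. The Mellin formula therefore continues analytically as
\[
\pi^{-z}\Gamma(z)\zeta_\Lambda(z)=\int_{a_0}^\infty(\vartheta-1)a^{z-1}da+\frac{a_0^{z-1}}{z-1}-\frac{a_0^z}z+\int_0^{a_0}\Big(\vartheta-\frac1a\Big)a^{z-1}da .
\]
Comparing the constant terms at $z=0$,
\[
\gamma_0+\log\pi+\zeta_\Lambda'(0)=4\pi(\mathcal S-T)+\log(4\pi T)+o(1).
\]

Suppose that $\Lambda$ is similar to $\Z+\omega\Z$, and let $\eta_D$ be Dedekind's function. Kronecker's limit formula states that $\zeta_\Lambda'(0)=-\log(4\pi^2\operatorname{Im}\omega\,|\eta_D(\omega)|^4)$. For $\omega=e^{\pi i/3}$, the Chowla--Selberg formula gives $|\eta_D(\omega)|=3^{1/8}\Gamma(1/3)^{3/2}/(2\pi)$. The limit is thus
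\[
-\frac12\log\frac{3\,\Gamma(1/3)^6}{32\pi^3}=C_\triangle. \qedhere
\]
\end{proof}

\end{document}
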